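\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
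\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fW}{\mathfrak W}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\red}{/\!\!/\!\!/}

\title[Deformations of Calabi--Yau threefolds]{Group representations and the deformations of Calabi--Yau threefolds with curves of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Calabi--Yau threefold $W$ with compound Du Val singularities may be singular along curves, and its Kuranishi space may then be obstructed and reducible. We attach to $W$ finitely many curve classes with integer multiplicities. They are the genus zero Gopakumar--Vafa invariants of a crepant resolution, when there is one. In physics they record the weights of the matter representation and the roots of the gauge group.

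We prove that these multiplicities determine the dimension of the Kuranishi space, and that they produce the extremal transitions predicted by the Higgs mechanism. We also prove that the deformations of $W$ are unobstructed if the second Chern class is positive on the anti-nef exceptional divisors. In that case we obtain a necessary and sufficient condition for $W$ to be smoothable. The singular curves, and the way the singularities degenerate along them, are arbitrary.
\end{abstract}

\maketitle

The deformations of a rational double point are governed by its root system \cite{Bri,Slo}. The base of the semiuniversal deformation is the quotient of a Cartan subalgebra by the Weyl group, and the roots which vanish at a point describe the singularities of the fiber. A Calabi--Yau threefold $W$ with canonical singularities is, at the general point of each singular curve, the product of a rational double point and a disk. One may ask whether the same root systems govern the Kuranishi space $\Def(W)$, and whether they tell us when $W$ can be smoothed. A smoothing of $W$, together with a crepant resolution, is an extremal transition between two families of Calabi--Yau threefolds.

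Much is known when the singularities are isolated. Friedman \cite{Fr} found the smoothing criterion for nodes. For terminal singularities Namikawa \cite{Na1} proved that $\Def(W)$ is smooth, and the smoothing problem was solved by Namikawa and Steenbrink \cite{NS,Na2}. Gross \cite{Gr2} treated isolated complete intersections. For recent work on the isolated case see \cite{FL,Ima,Wue}.

Curves of singularities behave differently. Gross \cite{Gr1} found a threefold with a single curve of $A_1$ singularities whose Kuranishi space is reducible. In \cite{Gr2} he asked when $\Def(W)$ is smooth, and how to estimate the dimensions of its components. He showed that the obstructions live near the singular locus. In \cite{Gr3} he studied the primitive contraction of one divisor $E$ onto a smooth curve, and proved smoothability unless the curve is rational and $E^3=7$ or $8$. We know of no general result beyond this case.

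String theory suggests where to look for an answer. It attaches to $W$ a gauge group $G$ and a matter representation, and it predicts that deforming $W$ is the same as breaking $G$ by the Higgs mechanism \cite{GMS,KMP,AKM}. For Weierstrass models, under genericity assumptions, Grassi and Morrison \cite{GM} proved that the invariant $\cR=\frac12\chi_{top}(X)+30K_B^2$ of a resolution $X$ counts the nonzero weights of the representation minus the roots of $G$ (see also \cite{GM2,GWe}). We start from the observation that $\cR$ equals $\chi(\Omega^1_W)-\chi(\Omega^1_X)$. In this form it needs no elliptic fibration, and it measures the change in the expected number of moduli.

\medskip

Let $W$ have compound Du Val (cDV) singularities, and let $X\to W$ be a projective crepant resolution, or more generally a $\Q$-factorial terminalization. We define integers $n_\beta=n_{-\beta}$ for the nonzero classes $\beta$ in the space $N$ spanned by the contracted curves. For a linear subspace $F\subset N$ we put
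\[
\delta(F)=\frac12\sum_{0\neq\beta\in F}n_\beta-\dim F .
\]
Our Main Theorem \ref{th:main} says the following.
\begin{itemize}
\item $\dim\Def(W)=\dim\Def(X)+\max_F\delta(F)$.
\item If $\delta(F)<\delta(N)$ for every $F\ne N$, then $W$ is smoothable, in every component of $\Def(W)$.
\item Suppose that $c_2\cdot D>0$ for every nonzero anti-nef exceptional divisor $D$, on $X$ and on its flops. Then $\Def(W)$ is smooth, and the preceding condition is also necessary for $W$ to be smoothable.
\end{itemize}
Gross's obstructed example has $c_2\cdot D=0$, so the strict inequality is needed. The condition on $c_2$ turns out to be the one by which Gaiotto and Witten \cite{GW} separate ``bad'' gauge theories from the others. The unobstructedness statement extends to canonical complete intersection singularities (Corollary \ref{cor:canonical}).

\medskip

We define the $n_\beta$ in Section \ref{sec:n} and bound the dimension of $\Def(W)$ from below in Section \ref{sec:first}. Section \ref{sec:physics} recalls what physics predicts. In Section \ref{sec:R} we express $\cR$ and $c_2$ in terms of the $n_\beta$. In Section \ref{sec:obs} we show that a nonzero obstruction space gives a nilpotent orbit along each singular curve, and that the weighted Dynkin diagrams of these orbits define a divisor with $c_2\cdot D\le0$. The Main Theorem is proved in Section \ref{sec:main} and compared with the Higgs branch in Section \ref{sec:rep}. Appendix I contains the Lie theory that we need, and Appendix II identifies the $n_\beta$ with Gopakumar--Vafa invariants.

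\section{The multiplicities $n_\beta$}\label{sec:n}

\subsection{Working assumptions}

\begin{definition}
A \emph{Calabi--Yau threefold} is a complex projective threefold $W$ with canonical singularities, $\omega_W\cong\cO_W$ and $H^1(\cO_W)=0$. We fix a generator $\varpi$ of $\omega_W$, and write $\rho(W)$ for the Picard number. A \emph{model} of $W$ is a projective crepant birational morphism $Y\to W$ with $Y$ normal. It is \emph{maximal} if $Y$ is $\Q$-factorial and terminal.
\end{definition}

Every model is dominated by a maximal one, and any two maximal models are connected by flops \cite{KM98}. We fix a maximal model $f:X\to W$; it need not be smooth.

Unless we say otherwise, \emph{$W$ has cDV singularities}. Equivalently, the fibers of $f$ have dimension at most one \cite[\S5.3]{KM98}. This holds for the Weierstrass model of a flat elliptic fibration. All models of $W$ are then cDV, so they have hypersurface singularities.

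Put $N=N_1(X/W)_\Q$. This space is dual to $\Pic(X)_\Q/\Pic(W)_\Q$, so it is unchanged by flops. We write $\beta>0$ if $\beta$ has positive degree on a fixed ample divisor of $X$.

\subsection{Rational double points}

Let $S$ be a rational double point in its standard quasi-homogeneous form, with minimal resolution $\tilde S$. Let $R$, $\fg$, $\fh$, $\fW$ be its root system, Lie algebra, Cartan subalgebra and Weyl group. We identify $\fh$ with its dual so that $(\alpha,\alpha)=2$. The roots are the classes of self-intersection $-2$ in $H_2(\tilde S)$. We use the following facts \cite{Bri,Slo,KaMo}.

\begin{itemize}
\item[(R1)] The semiuniversal deformation $\cV$ of $S$ has base $\fc=\fh/\fW$, so $T^1_S=T_0\fc$. Its pull-back to $\fh$ has a simultaneous resolution $\cZ$, which is the semiuniversal deformation of $\tilde S$. The singularities of the fiber $\cV_x$ have root system $R_x=\{\alpha:\alpha(x)=0\}$. There is a nowhere vanishing relative two-form $\omega_0$ with $\int_\alpha\omega_0=\alpha(x)$. The $\C^*$-action rescales $x$ and $\omega_0$ by the same factor.

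\item[(R2)] Let $S_J$ be obtained from $\tilde S$ by contracting a set $J$ of curves, which generate $R_J\subset R$. Its semiuniversal deformation $\cZ_J$ has base $\fh/\fW_J$ and blows down to the pull-back of $\cV$. Its fibers are obtained from those of $\cZ$ by contracting the curves with class in $R_J$.

\item[(R3)] Let $u$ be a holomorphic function on $\cV$, possibly depending on parameters. Then $\int_\alpha u\omega_0=\alpha(x)u_\alpha(x)$ with $u_\alpha$ holomorphic. If $\alpha(x)=0$, then $u_\alpha(x)$ is the value of $u$ at the point to which $\alpha$ is contracted.
\end{itemize}
At a general point of the hyperplane $\alpha=0$, (R3) is a computation for $A_1$; the rest follows by continuity.

\subsection{The definition}

Let $\Sigma_i$ be the curves in the singular locus of $W$. There is a finite set $P\subset W$, containing the isolated singularities, such that along $\Sigma_i^\circ=\Sigma_i\setminus P$ the map $f$ is analytically $\tilde S_i\times\Delta\to S_i\times\Delta$ \cite[1.14]{Re1}. Here $\Delta$ is a disk and $S_i$ is a rational double point, with root system $R_i$. Each root has a class $[\alpha]\in N$. Put $\Sigma=P\cup\bigcup\Sigma_i$.

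Choose a rational function $t$ on $W$ with these properties: it is a morphism to $\PP^1$ near $\Sigma$; it is nonconstant on each $\Sigma_i$; and at each $p\in P$ it is regular and its level surface has at worst a rational double point. A general pencil of hyperplane sections will do. Let
\[
\kappa_i=\sum_{q\in\Sigma_i^\circ}\ord_q(dt|_{\Sigma_i}).
\]
If $\Sigma_i$ is smooth of genus $g$ and $t$ is general, then $\kappa_i=2g-2$.

Let $p\in P$, and normalize $t(p)=0$. Write $W_t$, $X_t$ for the level surfaces near $p$ and $f^{-1}(p)$. Let $R_p$ be the root system of $W_0$. The surface $X_0$ contains no exceptional divisor, so by inversion of adjunction it is normal, and it is a partial resolution $S_J$ of $W_0$ (compare \cite[1.14]{Re2}). By (R2), $X$ is locally induced from $\cZ_J$ by a map $\Delta\to\fh/\fW_J$. We lift this map to a Puiseux series $x(t)\in\fh$ and put
\[
R_p^0=\{\alpha\in R_p:\alpha(x(t))\equiv0\},\qquad
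v(\alpha)=\ord_t\alpha(x(t))\quad(\alpha\notin R^0_p).
\]
For small $t\neq0$ the surface $X_t$ is the minimal resolution of $W_t$, whose singularities have root system $R_p^0$. Each $\alpha\in R_p$ is a cycle on $X_t$ and has a class $[\alpha]\in N$, which vanishes exactly when $\alpha\in R_J$. By (R3), $v(\alpha)$ is the order of vanishing of the period $\int_\alpha\varpi/dt$.

\begin{definition}\label{def:n}
For $0\ne\beta\in N$ and a subspace $F\subset N$, let
\begin{gather*}
n_\beta=\sum_i\kappa_i\,\#\{\alpha\in R_i:[\alpha]=\beta\}
+\sum_{p\in P}\ \sum_{\substack{\alpha\in R_p\setminus R_p^0\\ [\alpha]=\beta}}v(\alpha),\\
\delta(F)=\sum_{\beta\in F,\ \beta>0}n_\beta-\dim F .
\end{gather*}
\end{definition}

We have $n_{-\beta}=n_\beta$, and if $n_\beta\ne0$ then one of $\pm\beta$ is effective. The inner sum is an integer, because the roots of a given class are permuted by $\fW_J$. We keep $P$ and $t$ fixed throughout. When $X$ is smooth, $n_\beta$ is the genus zero Gopakumar--Vafa invariant of $\beta$ (Appendix II), but the proof of the Main Theorem does not use this.

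The second sum in $n_\beta$ is a form of the rule of Katz and Vafa \cite{KV} for reading matter from a degeneration. For isolated singularities it is the formula of \cite{BKL,NW}; see \cite{vG} for the vanishing of the invariants in the non-isolated case.

\subsection{Reflections and flops}

An exceptional prime divisor $E$ over $\Sigma_i$ meets $\tilde S_i$ in an orbit of curves under monodromy. Monodromy acts by diagram automorphisms, so these curves are either disjoint or form an adjacent pair. Let $C$ be one of them. For a divisor $D$ on $X$ put $s_E(D)=D+(D\cdot C)E$ in the first case and $s_E(D)=D+2(D\cdot C)E$ in the second. Let $\Gamma$ be the group generated by the $s_E$; it also acts on $N$.

\begin{lemma}\label{lem:weyl}
\begin{itemize}
\item[(a)] The $n_\beta$ are the same for all maximal models. If $X$ dominates a model $Y$, the multiplicities of $Y$ are the $n_\beta$ with $\beta\in N_1(X/Y)_\Q$.
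\item[(b)] The $n_\beta$ are invariant under $\Gamma$. Every divisor has a $\Gamma$-translate which is nef over $W$ on some maximal model. If $D\cdot C\ge0$ for all the curves $C$ above, no translation is needed.
\item[(c)] For each subspace $F$ there are $\gamma\in\Gamma$ and models $X'\to Y\to W$, with $X'$ maximal, such that $N_1(X'/Y)_\Q$ is contained in $\gamma F$ and contains every $\beta\in\gamma F$ with $n_\beta\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A flop is an isomorphism over $W\setminus P$. So it does not change the surfaces $X_t$ for $t\ne0$, their periods, or the restrictions of divisors to them. For $Y$ we use the same function $t$, and replace $P$ by the singular points of the level surfaces which lie over $P$. The root systems of $Y$ are then the components of the subsystems of $R_i$ and $R_p$ formed by the roots with class in $N_1(X/Y)_\Q$.

(b) On $\tilde S_i$, and on each $X_t$, the map $s_E$ is induced by the longest element in the Weyl group of the curves lying in $E$. For $X_t$ this element is a product of reflections in $R^0_p$. It fixes $x(t)$ and so preserves $v$. This gives the invariance.

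If $D\cdot C<0$, applying $s_E$ lowers the number of positive roots of $R_i$ on which $D$ is negative, and does not affect the other $R_j$. After finitely many steps $D\cdot C\geq0$ for all $C$. A divisorial contraction over $W$ contracts one of the curves $C$. Hence the $D$-minimal model program over $W$ consists of flops, and it ends with $D$ nef.

(c) Choose a divisor $D$ which vanishes on $F$ and on no class $[\alpha]$ outside $F$. By (b), a translate $\gamma D$ is nef over $W$ on some $X'$. It is semiample over $W$ by the base point free theorem, and defines $Y$. Every irreducible curve contracted in $W$ has the class of a root, so $Y$ has the stated properties.
\end{proof}

\section{A first look at $\Def(W)$: the expected dimension}\label{sec:first}

We have $H^2(\cO_W)=0$ by duality and $H^0(T_W)=0$ by \cite[8.6]{Kaw}. So line bundles extend uniquely to deformations, and $\Def(W)$ is the germ of an \'etale chart of the Deligne--Mumford stack of polarized Calabi--Yau threefolds. In particular its family is universal at all nearby points.

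\begin{definition}
Put $d(W)=\rho(W)+\chi(\Omega^1_W)$, where $\Omega^1_W$ is the sheaf of K\"ahler differentials. Let $\mathcal A_W$ be the cokernel of the map from $\Omega^1_W$ to its double dual $\Omega^{[1]}_W$.
\end{definition}

For smooth $W$ we have $d(W)=h^{2,1}(W)$. The next statement is close to \cite[Theorem 2.2]{Gr2}.

\begin{proposition}\label{pro:lower}
For any Calabi--Yau threefold, $\Def(W)$ has an obstruction space of dimension $h^1(\Omega^1_W)-\rho(W)$, and this number is at most $h^0(\mathcal A_W)$. If $W$ is cDV, every component of $\Def(W)$ has dimension at least $d(W)$. If moreover $H^0(\mathcal A_W)=0$, then $\Def(W)$ is smooth of dimension $d(W)$.
\end{proposition}

\begin{proof}
The cotangent complex $L_W$ differs from $\Omega^1_W$ at finitely many points at most. By Serre duality $\Ext^i(L_W,\cO_W)$ is therefore dual to $H^{3-i}(\Omega^1_W)$ for $i=1,2$.

Choose line bundles forming a basis of $\Pic(W)_\Q$. Deforming $W$ together with them is the same problem as deforming $W$. Its obstructions lie in $\Ext^2(\mathcal E,\cO_W)$, where $\mathcal E$ is the extension of $\cO_W^{\rho}$ by $L_W$ defined by their Chern classes \cite{Ill}. There is an exact sequence
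\[
0=H^2(\cO_W)^\rho\to\Ext^2(\mathcal E,\cO_W)\to\Ext^2(L_W,\cO_W)\to H^3(\cO_W)^\rho .
\]
The last map is dual to $c_1:\Pic(W)_\C\to H^1(\Omega_W^1)$, which is injective, as one sees on a resolution. This gives the dimension of the obstruction space.

Let $\pi:\tilde W\to W$ be a resolution. Then $\Omega^{[1]}_W=\pi_*\Omega^1_{\tilde W}$ by \cite{GKKP}. So $H^1(\Omega_W^{[1]})$ is the kernel of the map from $H^1(\Omega^1_{\tilde W})=\Pic(\tilde W)_\C$ to $H^0(R^1\pi_*\Omega^1_{\tilde W})$. A class in the kernel has degree zero on every contracted curve. As $W$ has rational singularities, it comes from $\Pic(W)_\C$ \cite[12.1.4]{KM92}. The torsion of $\Omega^1_W$ has finite support, and hence $h^1(\Omega^1_W)\le\rho(W)+h^0(\mathcal A_W)$.

If $W$ is cDV, then $\Omega^1_W$ is torsion free. Thus $h^0(\Omega^1_W)=0$, and $h^3(\Omega^1_W)=h^0(T_W)=0$. So the dimension of the tangent space minus that of the obstruction space is $d(W)$.
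\end{proof}

If the cDV singularities are isolated, $\Omega^1_W$ is reflexive and $\mathcal A_W=0$. In particular $\Def(X)$ is smooth of dimension $d(X)$, as in \cite{Na1}.

\begin{lemma}\label{lem:finite}
For every model $Y$, blowing down defines a finite map $\Def(Y)\to\Def(W)$.
\end{lemma}

\begin{proof}
The map exists by \cite[11.4]{KM92}. Its fiber over the origin parametrizes models of $W$. There are only countably many of these, since each is determined by a divisor class on $X$. A given threefold occurs only countably often in a universal family, so the fiber has dimension zero.
\end{proof}

\section{A look from string theory: the Higgs mechanism}\label{sec:physics}

This section explains the form of the results and is not used in the proofs.

String theory on $W$ is expected to give a gauge theory. Its group $G$ is reductive, with $N$ as the space of rational characters of a maximal torus. Its matter is a symplectic representation $V$, typically the sum of a complex representation and its dual. The weight multiplicities should satisfy
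\begin{equation}\label{eq:weights}
n_\beta=\dim V_\beta-2\dim\operatorname{Lie}(G)_\beta\qquad(\beta\neq0).
\end{equation}

An expectation value for the matter breaks $G$ to a subgroup. Let $F$ be the space of characters which vanish on the maximal torus of that subgroup. The rank drops by $\dim F$, and the number of neutral fields grows by $\delta(F)$. One therefore expects a family of threefolds with
\[
h^{1,1}=h^{1,1}(X)-\dim F,\qquad h^{2,1}=h^{2,1}(X)+\delta(F).
\]
This was worked out for nodes in \cite{GMS}, for a smooth curve of uniform $A_n$ singularities in \cite{KMP}, and for examples with monodromy in \cite{AKM}. Corollary \ref{cor:transition} constructs these families in general.

A second quantity comes from gauge theory in three dimensions. For a cocharacter $\lambda$ of $G$, the number $\frac12\sum_{\beta>0}n_\beta|\beta(\lambda)|$ is the charge of a monopole operator. Gaiotto and Witten \cite{GW} call a theory \emph{bad} if this number fails to be positive for some $\lambda\ne0$. We will see that on coroots it is an intersection number with $\frac12c_2$, and that only bad theories can have obstructed deformations.

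\section{Computing $\cR$ from the roots}\label{sec:R}

Let $L=L_{X/W}$ be the cone of $Lf^*\Omega^1_W\to\Omega^1_X$. It is a perfect complex, acyclic outside $f^{-1}(\Sigma)$. The same construction applies to flat families with hypersurface singularities, and commutes with base change.

\begin{theorem}\label{th:euler}
For every line bundle $M$ on $X$,
\[
\chi(X,L\otimes M)=\sum_{\beta>0}n_\beta\,(M\cdot\beta-1).
\]
\end{theorem}

The left side is the degree of a determinant line bundle on $\PP^1$. We construct a section of that bundle and count its zeros and poles. For a positive root write $m(\alpha)=M\cdot\alpha-1$.

\subsection{Step I: A canonical element for a rational double point}

Let $M$ be a line bundle on $S_J$. It is determined by its degrees on the exceptional curves, and it extends to $\cZ_J$. Let $L$ now denote the complex attached to the blow-down of $\cZ_J$. The direct image of $L\otimes M$ on $\fh/\fW_J$ is a perfect complex. It is acyclic away from the hyperplanes $\alpha=0$ with $\alpha\notin R_J$. So it has rank zero, and its determinant has a canonical meromorphic section $\theta$.

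On a disk transverse to a general point of such a hyperplane, the blow-down is the small resolution of a node, with exceptional curve $C$. In the chart $(a,as,b,bs)$ of that resolution, $L$ reduces to the Koszul complex of $(a,b)$ tensored with $ds$. Thus $L\cong\Omega_C^1=\cO_C(-2)$ and $\chi(L\otimes M)=M\cdot C-1$. It follows that on $\fh$
\begin{equation}\label{eq:theta}
\theta=(\text{unit})\cdot\prod_{\alpha>0,\ \alpha\notin R_J}\alpha^{m(\alpha)} .
\end{equation}

Take $J=\emptyset$. Let $\omega$ be a nowhere vanishing two-form on $S$, and extend it to the family. Define
\[
\sigma(S,\omega,M)=\Bigl(\theta\Big/\prod_{\alpha>0}\bigl(\textstyle\int_\alpha\omega\bigr)^{m(\alpha)}\Bigr)\Big|_{x=0}
\ \in\ \det R\Gamma(\tilde S,L_{\tilde S/S}\otimes M).
\]
By \eqref{eq:theta} and (R3), this element is nonzero and does not depend on the extension of $\omega$. Automorphisms of $M$ act trivially on the determinant, since the complex has rank zero and its direct image is supported at one point.

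Both $\theta$ and the periods are compatible with pull-back. So $\sigma$ can be computed from any deformation of $\tilde S$ whose general member has no exceptional curve. In particular it depends only on $(S,\omega,M)$. If $u$ is a unit with value $u_0$ at the singular point, (R3) gives
\begin{equation}\label{eq:scale}
\sigma(S,u\omega,M)=u_0^{-k}\,\sigma(S,\omega,M),\qquad k=\sum_{\alpha>0}m(\alpha).
\end{equation}

\subsection{Step II: A section over $\PP^1$}

The complex $Rf_*(L\otimes M)$ is supported on $\Sigma$, which is finite over $\PP^1$. Its direct image under $t$ has rank zero by Step I. So $\chi(L\otimes M)$ is the degree of its determinant $\Lambda$.

For all but finitely many $c\in\PP^1$, the fibration $t$ is a product near each point $q\in\Sigma\cap t^{-1}(c)$. For such $c$ put
\[
s(c)=\bigotimes_q\sigma\bigl((t^{-1}(c),q),\ \varpi/dt,\ M\bigr).
\]
By \eqref{eq:scale}, $s$ is a nowhere vanishing holomorphic section of $\Lambda$ over the complement of a finite set. The degree of $\Lambda$ is the sum of the winding numbers of $s$ at the remaining points. Near such a point $c$, both $\Lambda$ and $s$ are tensor products of contributions from the points of $\Sigma\cap t^{-1}(c)$. We treat these points one at a time.

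\subsection{Step III: The local contributions}

Let $p\in P$. For small $t\ne0$, the family $\cZ$ near $x(t)$ is a deformation of the resolution of each singular point of $W_t$, and $\theta$ is the product of their canonical sections. By (R3), up to a factor bounded away from $0$ and $\infty$, the section $s$ is the value at $x(t)$ of
\[
\theta\Big/\prod_{\alpha>0,\ \alpha\in R^0_p}\alpha^{m(\alpha)}.
\]
By \eqref{eq:theta} its winding number is $\sum m(\alpha)v(\alpha)$, summed over the positive roots outside $R_p^0\cup R_J$.

Let $q\in\Sigma_i^\circ$ be a point where $t|_{\Sigma_i}$ has ramification index $r$, and suppose first that $t(q)=0$. Write $W=S_i\times\Delta$ near $q$, with coordinates $(z,y)$, and let $k_i$ be the number $k$ of \eqref{eq:scale} for $S_i$. Using the $\C^*$-action on $S_i$, deform $t$ through the functions $t_\epsilon(z,y)=t(\epsilon\cdot z,y)$ with $|\epsilon|\le1$. They all have the same restriction to $\Sigma_i$. Step II applies to the whole family, and gives a nowhere vanishing section over the product of a punctured disk with the $\epsilon$-disk. Hence the winding number does not depend on $\epsilon$.

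For $\epsilon=0$ we may assume $t=y^r$. The direct image on $\Delta$ is then a constant complex of rank zero, and $\varpi/dt$ is a unit times $y^{1-r}\omega_0$. By \eqref{eq:scale}, each of the $r$ points over $t$ contributes a unit times $y^{(r-1)k_i}$. So the winding number in $t$ is $(r-1)k_i$.

If $t(q)=\infty$, we replace $t$ by $1/t$, and \eqref{eq:scale} gives an additional $-2rk_i$. In both cases $q$ contributes $k_i\ord_q(dt|_{\Sigma_i})$. Adding all the contributions and using Definition \ref{def:n} proves Theorem \ref{th:euler}. \qed

\begin{corollary}\label{cor:R}
\begin{itemize}
\item[(a)] $\chi(\Omega_W^1)-\chi(\Omega^1_X)=\sum_{\beta>0}n_\beta$.
\item[(b)] If a maximal model $X'$ dominates $Y$, then $d(Y)=d(X)+\delta(N_1(X'/Y)_\Q)$.
\item[(c)] If $D$ is an exceptional divisor, then $c_2(X)\cdot D=-\sum_{\beta>0}n_\beta\,D\cdot\beta$.
\end{itemize}
\end{corollary}

\begin{proof}
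Chern classes here are those of the virtual tangent bundles. By Riemann--Roch,
\[
\chi(L\otimes M)=\bigl(f^*c_2(W)-c_2(X)\bigr)\cdot M+\chi(\Omega^1_X)-\chi(\Omega^1_W).
\]
Taking $M$ trivial gives (a). Part (c) follows, since $f^*c_2(W)\cdot D=0$. By (a) and Lemma \ref{lem:weyl}(a), $d(X')=d(X)$. Applying (a) to $X'\to Y$ then gives (b).
\end{proof}

For a Weierstrass model over a smooth surface $B$ we have $\chi(\Omega_W^1)=-\frac12c_3(W)=30K_B^2$. For smooth $X$ we have $\chi(\Omega^1_X)=-\frac12\chi_{top}(X)$. So the left side of (a) is the invariant $\cR$ of \cite{GM}.

\begin{definition}\label{def:pos}
$W$ is \emph{positive} if $c_2(X')\cdot D>0$ for every maximal model $X'$ and every nonzero exceptional divisor $D$ on $X'$ such that $-D$ is nef over $W$.
\end{definition}

\begin{remark}\label{rem:pos}
For such $D$, Corollary \ref{cor:R}(c) reads $c_2(X')\cdot D=\sum_{\beta>0}n_\beta|D\cdot\beta|$. The right side is invariant under flops and under $\Gamma$. By Lemma \ref{lem:weyl}(b), $W$ is positive if and only if
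\[
\sum_{\beta>0}n_\beta\,|D\cdot\beta|>0\quad\text{for every nonzero exceptional divisor $D$ on $X$.}
\]
This is the condition of \cite{GW} for the semisimple part of $G$.
\end{remark}

\section{A second look at $\Def(W)$: the obstructions}\label{sec:obs}

\begin{theorem}\label{th:van}
If $W$ is positive, then $H^0(\mathcal A_W)=0$, and so $\Def(W)$ is smooth.
\end{theorem}

Let $a$ be a nonzero section of $\mathcal A_W$. We will construct a nonzero exceptional divisor $D$ with $\sum_{\beta>0}n_\beta|D\cdot\beta|\le0$. By Remark \ref{rem:pos} and Proposition \ref{pro:lower}, this proves the theorem.

We use the notation of Appendix I. There $e$ is a principal nilpotent element of $\fg$, and its centralizer $\fz$ is identified with $T_0^*\fc=(T^1_S)^*$. It is graded by the half-sum $\nu$ of the positive roots. A nonzero $\xi\in\fz$ has a weighted Dynkin diagram $\lambda$, lies in a subspace $\fz_\lambda$, and has a norm $\|\xi\|=|Q_\lambda(\xi)|^{1/2\mathsf h}$. Here $Q_\lambda$ is a polynomial and $\mathsf h$ is the Coxeter number.

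\subsection{Step I: From a section to a divisor}

Locally $\Omega^1_W$ is the cokernel of the map $\cO_W\to\cO_W^4$ given by the partial derivatives of an equation. Taking local cohomology along $\Sigma$ gives
\[
\mathcal A_W=\mathcal H^1_\Sigma(\Omega^1_W)=\mathcal Hom\bigl(\mathcal T^1,\mathcal H^2_\Sigma(\cO_W)\bigr),\qquad
\mathcal T^1=\mathcal Ext^1(\Omega^1_W,\cO_W).
\]
Thus $H^0(\mathcal A_W)$ is dual to $H^1(\mathcal T^1)$. Since $W$ is Cohen--Macaulay, $\mathcal A_W$ has no sections supported at points.

Let $t$ be any local function which is finite on $\Sigma$. The Grothendieck residue along the fibers of $t$ gives a functional
\begin{equation}\label{eq:res}
g\longmapsto\Res\bigl(a(g)\,\varpi/dt\bigr)
\end{equation}
on $t_*\mathcal T^1$, linear over functions of $t$. On each level surface it is the sum of the residues at the points of $\Sigma$.

By a \emph{chart} at a point of $\Sigma^\circ_i$ we mean an isomorphism of $W$ with $S_i\times\Delta$, with coordinate $t$ on $\Delta$, such that the ratio of $\varpi$ and $\omega_0\wedge dt$ equals $1$ along $\Sigma_i$. Every local function which restricts to a coordinate on $\Sigma_i$ belongs to a chart: use it as the second projection, and rescale $S_i$. In a chart $\mathcal T^1=T^1_{S_i}\otimes\cO_\Delta$, and \eqref{eq:res} is a holomorphic function $\xi(t)\in\fz$. It determines $a$, by local duality.

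Suppose that $a\ne0$ along $\Sigma_i$. Let $\lambda$ be the diagram of $\xi(t)$ for general $t$. Then $\xi(t)\in\fz_\lambda$ for all $t$.

\begin{lemma}\label{lem:chart}
The diagram $\lambda$, as a labelling of the exceptional curves, does not depend on the chart. Up to a root of unity, neither does the holomorphic tensor $Q_\lambda(\xi)\,(\partial/\partial t)^{2\mathsf h(\lambda,\nu)}$ on $\Sigma_i^\circ$.
\end{lemma}

\begin{proof}
Two charts with the same $t$ differ by a family of automorphisms of $S_i$ which preserve $\omega_0$ at the singular point. By Lemma \ref{lem:KS} with $x=0$, these act on $\fz$ through diagram automorphisms and elements of the group $\cU$. Diagram automorphisms have finite order, and $\cU$ preserves $\lambda$ and $Q_\lambda$ by Lemma \ref{lem:nil}(b).

Now replace $t$ by $t'$, keeping the projection to $S_i$. Let $c=dt/dt'$ along $\Sigma_i$. By Lemma \ref{lem:nil}(c), $\fz_\lambda$ is the annihilator of a submodule $I\subset T^1_{S_i}$. Local duality shows that $a$ kills $I\otimes\cO_\Delta$. So the functional computed with $t'$ again lies in $\fz_\lambda$.

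By the same lemma, $Q_\lambda$ is a product of homogeneous linear forms on $\fz_\lambda$, each given by an element $g$ with $\mathfrak mg\subset I$. For such $g$, the class $a(g)\varpi$ is killed by the ideal of $\Sigma_i$. It is therefore a one-form on $\Sigma_i$, and \eqref{eq:res} is its quotient by $dt$. Passing to $t'$ multiplies each linear form by $c$.

To obtain a chart we must still rescale $S_i$ by $c$. A linear form of degree $m$ corresponds to an invariant polynomial of degree $m+1$, so this multiplies it by $c^{-m-1}$. The net factor is $c^{-m}$. The degrees $m$ add up to $2\mathsf h(\lambda,\nu)$ by \eqref{eq:norm}. Hence $Q_\lambda(\xi)$ is multiplied by $(dt'/dt)^{2\mathsf h(\lambda,\nu)}$. In particular it remains nonzero, so the diagram is still $\lambda$.
\end{proof}

We obtain a diagram $\lambda_i$ along each $\Sigma_i$, invariant under monodromy; put $\lambda_i=0$ if $a$ vanishes along $\Sigma_i$. Each $\lambda_i$ is an integral combination of simple roots, that is, a cycle on $\tilde S_i$. Together they define a nonzero exceptional divisor $D$, with $D\cdot\alpha=-\alpha(\lambda_i)$ for $\alpha\in R_i$. We put
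\[
w_i=(\lambda_i,\nu)=\frac12\sum_{\alpha\in R_i,\ \alpha>0}|D\cdot\alpha| .
\]

\subsection{Step II: The order of vanishing at a point of $P$}

Return to the fixed function $t$, and let $p\in P$ with $t(p)=0$. For small $t\ne0$ let $q_b$ be the singular points of $W_t$. Let $\xi_b$ be the value of $\xi$ at $q_b$, in a chart with coordinate $t$.

\begin{lemma}\label{lem:estimate}
As $t\to0$ the $\|\xi_b\|$ are bounded, and
\[
\ord_t\prod_{\xi_b\ne0}\|\xi_b\|\ \geq\ \frac12\sum_{\alpha\in R_p\setminus R^0_p,\ \alpha>0}|D\cdot\alpha|\,v(\alpha).
\]
\end{lemma}

\begin{proof}
Let $\fg$ be the Lie algebra of $R_p$. Let $\fl\supset\fh$ be the Levi subalgebra with root system $R_p^0$; its simple factors correspond to the $q_b$. Let $e_\fl$ be the sum of the simple root vectors of $\fl$. Let $\lambda=\sum\lambda_b$ be the cycle cut out by $D$ on $X_t$, so that $D\cdot\alpha=-\alpha(\lambda)$ for all $\alpha\in R_p$. We may assume $\lambda\ne0$.

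A vector field along the classifying map $\Delta\to\fc$ defines a first order deformation of $W$, and hence a section of $\mathcal T^1$. Composing with \eqref{eq:res} gives a holomorphic cotangent vector along this map. Write it as $dH_t$, where $H_t$ is a linear combination of the basic invariant polynomials of $\fg$ with coefficients holomorphic in $t$, also at $t=0$.

For $t\ne0$ the element $x(t)+e_\fl$ is regular. Put
\[
\xi^0(t)=\nabla H_t\bigl(x(t)+e_\fl\bigr).
\]
The functional \eqref{eq:res} is the sum of the residues at the $q_b$. So Lemma \ref{lem:KS} gives $\xi^0=\sum\xi'_b$, where $\xi'_b$ lies in the $b$-th simple factor of $\fl$. It is obtained from $\xi_b$ by an element of $\cU$ and by rescaling the graded components with powers of $u(q_b)$. Here $u$ is the unit $(\varpi/dt)/\omega_0$; it appears because charts are normalized with $\varpi/dt$, and Lemma \ref{lem:KS} with $\omega_0$. By Lemma \ref{lem:nil}, $\xi_b'$ has diagram $\lambda_b$, and $\|\xi'_b\|/\|\xi_b\|$ is bounded away from $0$ and $\infty$. Since $\xi^0(t)$ is bounded, so are the $\|\xi_b\|$.

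Choose a new system of positive roots in $R_p$ which contains the positive roots of $\fl$ and makes $\lambda$ dominant. The right side of the lemma is unchanged, because its terms are even in $\alpha$. Let $B$ and $e$ refer to this system.

The element $\xi^0$ has diagram $\lambda$ in $\fg$. Consider its norm in $\fg$, and the product of the norms of its components. Both are functions on the eigenspace $\fl\cap\fg_2$ of $\ad\lambda$. The centralizer of $\lambda$ in the derived group of $\fl$ has an open orbit there. Both functions are nonzero on this orbit and transform by the same character, as in \eqref{eq:norm}. So they are proportional.

By Lemma \ref{lem:conj} there is $b(t)\in B$ which carries $x(t)+e_\fl$ to $x(t)+e$. Since $\nabla H_t$ is equivariant,
\[
\Ad(b(t))\,\xi^0(t)=\nabla H_t\bigl(x(t)+e\bigr),
\]
and the right side is bounded as $t\to0$. Taking norms, and using \eqref{eq:norm} and Lemma \ref{lem:conj}, we find that
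\[
\|\xi^0(t)\|\prod_{\alpha>0,\ \alpha\notin R_p^0}|\alpha(x(t))|^{-\alpha(\lambda)/2}
\]
is bounded. As $\alpha(\lambda)=|D\cdot\alpha|$ for these roots, the lemma follows.
\end{proof}

\subsection{Step III: Counting zeros}

Suppose $\lambda_i\ne0$, and compute $\xi$ along $\Sigma_i$ with the fixed function $t$. By Lemmas \ref{lem:chart} and \ref{lem:estimate}, a power of $Q_{\lambda_i}(\xi)$ is a nonzero meromorphic function on the normalization of $\Sigma_i$. So the orders of $\|\xi\|$ at all points of the normalization add up to zero.

At $q\in\Sigma_i^\circ$ the order is at least $w_i\ord_q(dt|_{\Sigma_i})$, because the tensor in Lemma \ref{lem:chart} is holomorphic. The orders on the branches through $p\in P$ add up to $\ord_t\prod\|\xi_b\|$. Summing over $i$ and using Lemma \ref{lem:estimate},
\[
0\ \geq\ \sum_iw_i\kappa_i+\frac12\sum_{p\in P}\ \sum_{\alpha\in R_p\setminus R_p^0,\ \alpha>0}|D\cdot\alpha|\,v(\alpha)
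\ =\ \frac12\sum_{\beta>0}n_\beta\,|D\cdot\beta| .
\]
This proves Theorem \ref{th:van}. \qed

\medskip

Now let $W$ have arbitrary canonical singularities. Extracting the crepant divisors which lie over points \cite[1.4.3]{BCHM} gives a cDV model $W'$, isomorphic to $W$ outside finitely many points of $W$.

\begin{corollary}\label{cor:canonical}
Let $W$ be a Calabi--Yau threefold whose local obstruction spaces $T^2_{W,p}$ all vanish, for instance a local complete intersection. Suppose that some cDV model $W'$, isomorphic to $W$ outside finitely many points of $W$, is positive. Then $\Def(W)$ is smooth.
\end{corollary}

\begin{proof}
The sections of $\mathcal A_W$ supported at $p$ form the group $H^1_p(\Omega^1_W)$. This vanishes, being dual to $T^2_{W,p}$. Reflexive one-forms pull back to $W'$ \cite{GKKP}, so there is a map $H^0(\mathcal A_W)\to H^0(\mathcal A_{W'})$. Its kernel consists of sections with finite support, so it is injective. Now apply Theorem \ref{th:van} and Proposition \ref{pro:lower}.
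\end{proof}

\section{Another look at $\Def(W)$: the Main Theorem}\label{sec:main}

\begin{theorem}\label{th:main}
Let $W$ be a Calabi--Yau threefold with cDV singularities, not necessarily isolated, and let $X$ be a maximal model.
\begin{itemize}
\item[(i)] Every irreducible component of $\Def(W)$ has dimension $\dim\Def(X)+\delta(F)$ for some subspace $F\subset N$ with $\delta(F)\ge\delta(N)$, and
\[
\dim\Def(W)=\dim\Def(X)+\max_{F\subset N}\delta(F).
\]
\item[(ii)] The general member of every component is smooth with Picard number $\rho(W)$ if and only if
\begin{equation}\label{eq:crit}
\delta(F)<\delta(N)\quad\text{for every subspace }F\neq N.
\end{equation}
\item[(iii)] If $W$ is positive, then $\Def(W)$ is smooth of dimension $\dim\Def(X)+\delta(N)$, and $W$ is smoothable if and only if \eqref{eq:crit} holds.
\end{itemize}
\end{theorem}

We first show that each component of $\Def(W)$ comes from a model of $W$, and then compare dimensions. The first step extends arguments of \cite[Lemma 1.6]{Gr3} and \cite{Na2}.

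\subsection{Step I: From a component to a model}

\begin{proposition}\label{pro:model}
For each component $Z$ of $\Def(W)$ there is a model $Y$ with $\dim Z=d(Y)$. If $Y=W$, the general member of $Z$ is smooth with Picard number $\rho(W)$.
\end{proposition}

\begin{proof}
We work in an \'etale chart, and write $W_z$ for the fiber over $z$. A maximal model of the geometric generic fiber over $Z$ spreads out over a generically finite cover of $Z$. For very general $z\in Z$ this gives a maximal model $X_z$ of $W_z$ such that $\Def(X_z)$ maps onto the germ of $Z$ at $z$. The map is finite by Lemma \ref{lem:finite}. So $\dim Z=d(X_z)$. By Corollary \ref{cor:R}(b), this holds for every maximal model of $W_z$.

Choose an irreducible curve in $Z$ through the origin and a very general point. Let $T$ be a smooth finite cover of this curve, with a point $0$ over the origin. Take $T$ large enough that a maximal model of the geometric generic fiber, and generators of its divisor class group, are defined over $\C(T)$. Let $\mathcal W\to T$ be the induced family. Its total space has Gorenstein canonical singularities. Let $\mathcal Y\to\mathcal W$ be a $\Q$-factorial terminalization \cite[1.4.3]{BCHM}. By the choice of $T$, its very general fiber $Y_z$ is a maximal model of $W_z$.

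By inversion of adjunction the pair $(\mathcal W,W)$ is purely log terminal. Hence no crepant exceptional divisor of $\mathcal W$ has its center in $W$. So the fiber $Y$ of $\mathcal Y$ over $0$ is the proper transform of $W$, and $(\mathcal Y,Y)$ is purely log terminal. It follows that $Y$ is normal and is a model of $W$.

Line bundles on $Y$ extend to nearby fibers, and line bundles on $Y_z$ specialize because $\mathcal Y$ is $\Q$-factorial. Numerical triviality is detected by intersection numbers with an ample class, by the Hodge index theorem. Hence $\rho(Y)=\rho(Y_z)$. The fibers are reduced local complete intersections, so $\Omega^1_{\mathcal Y/T}$ is flat over $T$. Therefore $d(Y)=d(Y_z)=\dim Z$.

If $Y=W$, then $\mathcal Y\to\mathcal W$ is an isomorphism near the central fiber. So $W_z$ is $\Q$-factorial and terminal, and it is smoothable by \cite[Theorem 1.3]{NS}. As $Z$ is the only component through $z$, its general member is smooth. Its Picard number is $\rho(Y)=\rho(W)$.
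\end{proof}

\subsection{Step II: Comparing dimensions}

Recall that $\dim\Def(X)=d(X)$ and $d(W)=d(X)+\delta(N)$.

\smallskip

(i) By Proposition \ref{pro:model} and Corollary \ref{cor:R}(b), a component has dimension $d(X)+\delta(F)$ with $F=N_1(X'/Y)_\Q$. By Proposition \ref{pro:lower}, $\delta(F)\geq\delta(N)$.

Conversely, let $F$ be any subspace. The model $Y$ of Lemma \ref{lem:weyl}(c) satisfies
\begin{equation}\label{eq:Y}
d(Y)\ge d(X)+\delta(F),\qquad\rho(Y)\geq\rho(X)-\dim F .
\end{equation}
Lemma \ref{lem:finite} and Proposition \ref{pro:lower} give $\dim\Def(W)\ge\dim\Def(Y)\ge d(Y)$. This proves (i).

\smallskip

(ii) Suppose that \eqref{eq:crit} holds. The subspace attached to each component in (i) must then be $N$. So $Y=W$, and Proposition \ref{pro:model} applies.

Conversely, suppose that the general member of every component is smooth with Picard number $\rho(W)$. Then every component has dimension $d(W)$. If $F\ne N$ and $\delta(F)\geq\delta(N)$, then \eqref{eq:Y} gives a model $Y$ with $d(Y)\ge d(W)$ and $\rho(Y)>\rho(W)$. By Lemma \ref{lem:finite}, $\Def(Y)$ maps onto some component of $\Def(W)$. Over a general point $z$ of that component, $Y_z$ is a model of the smooth threefold $W_z$, so $Y_z=W_z$. Thus $\rho(W_z)\geq\rho(Y)>\rho(W)$, a contradiction.

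\smallskip

(iii) By Theorem \ref{th:van} and Proposition \ref{pro:lower}, $\Def(W)$ is smooth of dimension $d(W)$, and $h^1(\Omega^1_W)=\rho(W)$. If a nearby fiber $W_z$ is smooth, semicontinuity gives $\rho(W_z)=h^1(\Omega^1_{W_z})\le\rho(W)$. Equality holds because line bundles extend. So (iii) follows from (ii). \qed

\begin{corollary}\label{cor:transition}
Let $F\subset N$ be a subspace such that $\delta(F')<\delta(F)$ for all $F'\subsetneq F$. Then some model of $W$ deforms to a smooth Calabi--Yau threefold with
\[
h^{1,1}=\rho(X)-\dim F,\qquad h^{2,1}=\dim\Def(X)+\delta(F).
\]
\end{corollary}

\begin{proof}
The hypothesis implies that $F$ is spanned by classes with $n_\beta\ne0$. So the model $Y$ of Lemma \ref{lem:weyl}(c) has $N_1(X'/Y)_\Q=\gamma F$. By Lemma \ref{lem:weyl}(a) and (b), $Y$ satisfies \eqref{eq:crit}.
\end{proof}

\subsection{Some cases}

{\bf Case I: nodes.} Suppose that $X\to W$ is a small resolution of a nodal threefold. Then $W$ is positive, and for $\beta>0$ the number $n_\beta$ counts the exceptional curves of class $\beta$. Condition \eqref{eq:crit} says that each curve lies in the span of the others. This is Friedman's criterion.

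\medskip

{\bf Case II: $G=\SU(m)$.} Let $W$ be $\Q$-factorial and singular along a smooth curve of genus $g$. Suppose that the singularity is $A_{m-1}$ without monodromy, except at $k$ points with local equation $xy=z^m(z-t)$. Each root contributes $2g-2$ to the $n_\beta$. Each weight of the fundamental representation, and each weight of its dual, contributes $k$. So
\[
\cR=(g-1)(\dim G-\rk G)+km,
\]
in agreement with \cite{GM}. For traceless $\lambda$ we have $\sum_{i<j}|\lambda_i-\lambda_j|\le(m-1)\sum|\lambda_i|$, with equality for a root. Hence $W$ is positive exactly when $g\ge2$, or $g=1$ and $k\geq1$, or $g=0$ and $k\ge2m-1$.

For $m=2$ and $g=0$, condition \eqref{eq:crit} reads $k\geq2$, that is $E^3\le6$, as in \cite[Theorem 1.7]{Gr3}. The obstructed threefold of \cite{Gr1} has $m=2$, $g=0$, $k=2$, and there $c_2\cdot E=0$.

\medskip

{\bf Case III: an orbifold.} Let $W$ be the quotient of a product of three elliptic curves by the group $(\mathbb Z/2)^2$ of even sign changes. It has $48$ rational curves of $A_1$ singularities and $64$ points $w^2=xyz$, four on each curve.

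At each such point $R_p=D_4$ and $R_p^0=3A_1$. There are $16$ further roots with nonzero class, all with $v=\frac12$. They give the eight classes with degrees $(\pm1,\pm1,\pm1)$ on the three exceptional divisors, each with multiplicity one.

Let $D$ have coefficients $a,b,c\ge0$ on these divisors. The point contributes at least $2(a+b+c)$ to the sum in Remark \ref{rem:pos}, and its share of the contribution of the three curves is $-(a+b+c)$. So $W$ is positive, and $\Def(W)$ is smooth of dimension $3+(256-96-48)=115$. This is the number of moduli of double covers of $(\PP^1)^3$ branched in degree $(4,4,4)$.

\begin{remark}
Positivity cannot be dropped from the last assertion of the Main Theorem. If $m=2$, $g=1$ and $k=0$ in Case II, then \eqref{eq:crit} fails, but $W$ is smoothable \cite[Theorem 1.3]{Gr3}, with a jump in the Picard number. When $W$ is not positive and \eqref{eq:crit} fails, we do not decide whether some component of $\Def(W)$ is a smoothing component.
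\end{remark}

\section{Another look at $\delta$: representation theory}\label{sec:rep}

The maximum in the Main Theorem is the dimension of the Higgs branch. Let $G$ be a connected reductive group, with maximal torus $T$ and rational character space $N$. Let $V$ be a symplectic representation with moment map $\mu$. The Higgs branch is $V\red G=\mu^{-1}(0)/\!\!/G$.

\begin{proposition}
If $(G,V)$ satisfies \eqref{eq:weights}, then
\[
\dim\Def(W)-\dim\Def(X)=\tfrac12\bigl(\dim V\red G-\dim V^T\bigr).
\]
\end{proposition}

\begin{proof}
A subspace $F$ is the annihilator of a subtorus $T_F$. Let $G_F$ be the centralizer of $T_F$ modulo $T_F$. Then \eqref{eq:weights} gives
\begin{equation}\label{eq:rep}
\dim V^T+2\delta(F)=\dim V^{T_F}-2\dim G_F .
\end{equation}

Take a general point of a component of $V\red G$. Let $H$ be the stabilizer of the corresponding closed orbit; after conjugation its maximal torus is some $T_F$. As an $H$-module, $V$ is the sum of the tangent space to the orbit, its dual, and a symplectic slice $U=U^H\oplus U'$. By the slice theorem \cite{Los}, $V\red G$ is locally $U^H\times U'\red H$.

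Stabilizers are constant up to conjugacy near a general point, so $U'\red H$ is a point. A vector of $U'$ fixed by $T_F$ has a closed orbit and zero moment, so it vanishes. The component therefore has dimension $\dim U^{T_F}$, which equals \eqref{eq:rep}.

The zero fiber of the moment map of $U'$ lies in the null cone. The null cone is swept out by the orbits through finitely many isotropic subspaces, by the Hilbert--Mumford criterion. Orbits are orthogonal to the zero fiber, so that fiber is isotropic. Thus $\dim U'-\dim H\le\frac12\dim U'$, and so $\dim U^H\ge\dim V-2\dim G$.

Apply this inequality to $(G_F,V^{T_F})$, for arbitrary $F$. The map $V^{T_F}\red G_F\to V\red G$ is finite \cite{Luna}, so $\dim V\red G$ is at least \eqref{eq:rep}. Hence $\dim V\red G=\dim V^T+2\max\delta$, and Theorem \ref{th:main}(i) finishes the proof.
\end{proof}

\section*{Appendix I: Nilpotent elements and first order deformations}
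\renewcommand{\thesection}{I}\setcounter{theorem}{0}\setcounter{equation}{0}

Let $\fg$ be simple and simply laced, with Coxeter number $\mathsf h$. Let $B$ be the positive Borel subgroup of the adjoint group, $\fb$ its Lie algebra, and $\nu$ the half-sum of the positive roots. Let $e$ be the sum of the simple root vectors, and complete it to an $\mathfrak{sl}_2$-triple $(e,2\nu,e^-)$.

For a regular element $\Phi$, the map $dH\mapsto\nabla H(\Phi)$ identifies the cotangent space of $\fc$ at the image of $\Phi$ with the centralizer of $\Phi$ \cite{Kos}. In particular $T^*_0\fc$ is the centralizer $\fz$ of $e$. This space consists of nilpotent elements. It is graded by $\ad\nu$, and the part of degree $m$ corresponds to the basic invariants of degree $m+1$. At most one graded part has dimension two, and none has larger dimension.

Let $\lambda\in\fh$ be the weighted Dynkin diagram of a nonzero nilpotent orbit, that is, its dominant Jacobson--Morozov element. Let $\fg_k$ be the eigenspaces of $\ad\lambda$. For $\xi\in\fg_{\geq2}$ with component $\xi_2\in\fg_2$, put
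\[
Q_\lambda(\xi)=\prod_{k>0}\det\bigl((\ad\xi_2)^k:\fg_{-k}\to\fg_k\bigr)^k,\qquad
\|\xi\|=|Q_\lambda(\xi)|^{1/2\mathsf h}.
\]
The orbit meets $\fg_{\ge2}$ in the dense open set $Q_\lambda\ne0$; see \cite[Chapters 3 and 4]{CM}. The polynomial $Q_\lambda$ is a semi-invariant of the parabolic subgroup of $\lambda$, with character $\sum_{\alpha\in R}\alpha(\lambda)\alpha=2\mathsf h\lambda$. In particular
\begin{equation}\label{eq:norm}
Q_\lambda(\Ad(b)\xi)=\lambda(b)^{2\mathsf h}Q_\lambda(\xi),\qquad\|\Ad(b)\xi\|=|\lambda(b)|\,\|\xi\|\qquad(b\in B).
\end{equation}
We put $\fz_\lambda=\fz\cap\fg_{\geq2}$.

A $\fW$-equivariant automorphism of the germ $(\fh,0)$ acts on $\fc$, and hence on $\fz$. Let $\cU$ be the group of linear maps of $\fz$ which come from automorphisms tangent to the identity. It is connected and unipotent.

\begin{lemma}\label{lem:KS}
Let $x\in\fh$, and let $q$ be a singular point of $\cV_x$. Choose an isomorphism of $(\cV_x,q)$ with a standard germ $S'$, such that the ratio of $\omega_0$ and $\omega_0'$ is $1$ at $q$. Use it to identify the root system $R'$ of $S'$ with a component of $R_x$. Let $\fl$ be the centralizer of $x$, and $e_\fl$ the sum of its simple root vectors. Then the transpose of the Kodaira--Spencer map $T_x\fc\to T^1_{S'}$ is an element of $\cU'$, followed by the inclusion of $\fz'$ in the centralizer of $x+e_\fl$.
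\end{lemma}

\begin{proof}
Near $q$ the family is induced by a map $(\fc,x)\to(\fc',0)$, whose differential is the Kodaira--Spencer map. The periods of $\omega'_0$ lift it to a map $\psi:(\fh,x)\to(\fh',0)$. This lift is equivariant for $\fW'$ and invariant under the other factors of the stabilizer $\fW_x$. By (R3), its differential is the orthogonal projection.

Equivariance shows that $\psi$ vanishes on the fixed locus of $\fW'$. On $x+\fh'$ it is an equivariant automorphism tangent to the identity. The map $\fh/\fW_x\to\fc$ is a local isomorphism at $x$. So the Kodaira--Spencer map is the projection onto the factor $T_0\fc'$, followed by the transpose of an element of $\cU'$. Finally, at a point of $\fl$ the gradient of an invariant polynomial equals the gradient of its restriction to $\fl$.
\end{proof}

\begin{lemma}\label{lem:nil}
Let $0\neq\xi\in\fz$ have diagram $\lambda$.
\begin{itemize}
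\item[(a)] $\xi\in\fz_\lambda$.
\item[(b)] The elements of $\cU$ preserve $\fz_\lambda$, the diagram of $\xi$, and $Q_\lambda(\xi)$. Rescaling the graded components of $\xi$ by nonzero numbers preserves its diagram, and multiplies $Q_\lambda(\xi)$ by a monomial in those numbers.
\item[(c)] $\fz_\lambda$ is the annihilator of an $\cO_S$-submodule $I\subset T^1_S$. On $\fz_\lambda$, the polynomial $Q_\lambda$ is a product of homogeneous linear forms. Each is given by some $g\in T^1_S$ with $\mathfrak mg\subset I$, where $\mathfrak m$ is the maximal ideal of $\cO_S$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The Jacobson--Morozov parabolic of $\xi$ contains the centralizer of $\xi$, and so it contains $e$. It therefore contains $\fb$, the only Borel subalgebra through $e$. So it equals $\fg_{\geq0}$, and the filtration attached to $\xi$ is $\fg_{\ge k}$.

(b) Call a linear automorphism of $\fz$ \emph{tame} if it preserves $\fz\cap\mathfrak a$ for every $\fb$-stable subspace $\mathfrak a\subset\fg$. By (a), a tame map sends $\xi$ into $\fg_{\ge2}$, and hence into the closure of its orbit. The same holds for the inverse, so tame maps preserve diagrams. Rescalings of the graded parts are tame, because $\nu\in\fb$.

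We claim that $\cU$ is tame. Invariant vector fields on $\fh$ are combinations of gradients of invariants, with invariant coefficients \cite{Sol}. So the Lie algebra of $\cU$ is spanned by the operators $dH\mapsto d(\nabla H',\nabla H)$, with $H'$ a basic invariant of degree at least three. (This is the linearized convolution of invariants of Arnold and Givental \cite{Giv}.)

Let $\zeta=\nabla H(e)$ and $\zeta'=\nabla H'(e)$ have degrees $m$ and $m'$. The operator sends $\zeta$ to the sum of the derivative of $\nabla H'$ along $\zeta$ and the derivative of $\nabla H$ along $\zeta'$, both taken at $e$. We have $\zeta=-\frac1{2m}[[e^-,\zeta],e]$, and likewise for $\zeta'$. As gradients are equivariant, the image of $\zeta$ is
\[
-\frac1{2m}[[e^-,\zeta],\zeta']-\frac1{2m'}[[e^-,\zeta'],\zeta]
=-\Bigl(\frac1{2m}+\frac1{2m'}\Bigr)[[e^-,\zeta'],\zeta].
\]
Here we used $[\zeta,\zeta']=0$. Since $[e^-,\zeta']\in\fb$ and $\fz\cap\mathfrak a$ is graded, the claim follows.

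A connected group of tame maps preserves the zero set of $Q_\lambda$ in $\fz_\lambda$. So it multiplies $Q_\lambda$ by a character. For $\cU$ this character is trivial, and for the rescalings it is a monomial.

(c) By (b), $Q_\lambda$ is homogeneous in each graded part of $\fz_\lambda$. These parts have dimension at most two, so $Q_\lambda$ is a product of homogeneous linear forms. Each is fixed by the connected unipotent group $\cU$.

Let $\mathsf E$ be the Euler vector field of $S$, and let $h\in\mathfrak m$ be homogeneous. The flow of $h\mathsf E$ preserves $\omega_0$ at the singular point. By Lemma \ref{lem:KS} it acts on $\fz$ through $\cU$. On the Jacobian ring $T^1_S$ its infinitesimal action is $g\mapsto(\deg g-d)\,hg$, where $d$ is the degree of the equation of $S$. For a rational double point every nonzero homogeneous $g\in T^1_S$ has degree less than $d$. So the graded $\cU$-stable subspace $I$ is a submodule. If $g$ is homogeneous and fixed by $\cU$ modulo $I$, then $\mathfrak mg\subset I$.
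\end{proof}

The last lemma is related to the cocycle in \cite{DG}.

\begin{lemma}\label{lem:conj}
Let $\fl\supset\fh$ be a Levi subalgebra with root system $R^0$, and let $e_\fl$ be the sum of the root vectors for the basis of $R^0$ which consists of positive roots. Let $\lambda$ lie in the lattice spanned by $R^0$. For every $x\in\fh$ with $R_x=R^0$ there is $b\in B$ with $\Ad(b)(x+e_\fl)=x+e$, and
\[
|\lambda(b)|=C\prod_{\alpha>0,\ \alpha\notin R^0}|\alpha(x)|^{-\alpha(\lambda)/2},
\]
where $C>0$ does not depend on $x$.
\end{lemma}

\begin{proof}
The map $(b,x)\mapsto\Ad(b)(x+e)$ is a smooth surjection from $B\times\fh$ onto the set of elements of $\fb$ which are regular in $\fg$ \cite{Kos}. So $b$ exists. It is unique up to the centralizer of $x+e_\fl$ in $B$, on which $\lambda$ is trivial. Thus $\lambda(b)$ is an invertible regular function on a complement of hyperplanes in the center of $\fl$. It is enough to find its order along each hyperplane.

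Let $x_0$ be a general point of one of them. Let $\fl'$ be its centralizer, with root system $R'$. For $x$ near $x_0$ the element $x+e_{\fl'}$ is regular. By smoothness it is conjugate to $x+e$ by an element of $B$ depending holomorphically on $x$. So we may work in $\fl'$, and take $x=x_0+sy$ with $y\in[\fl',\fl']$.

Let $b_1\in B$, in the Levi subgroup of $\fl'$, carry $y+e_\fl$ to $y+e_{\fl'}$. Let $\nu_\fl$ and $\nu_{\fl'}$ be the half-sums of positive roots. Then $s^{-\nu_{\fl'}}b_1s^{\nu_\fl}$ carries $x+e_\fl$ to $x+e_{\fl'}$. Hence the order of $\lambda(b)$ along the hyperplane is
\[
-(\lambda,\nu_{\fl'}-\nu_\fl)=-\frac12\sum_{\alpha>0,\ \alpha\in R'\setminus R^0}\alpha(\lambda).\qedhere
\]
\end{proof}

\section*{Appendix II: The $n_\beta$ as Gopakumar--Vafa invariants}
\renewcommand{\thesection}{II}\setcounter{theorem}{0}\setcounter{equation}{0}

Suppose that $X$ is smooth and $\beta>0$. Let $M_\beta$ be the moduli space of stable one-dimensional sheaves of class $\beta$ with $\chi=1$. Katz \cite{Katz} defines the genus zero Gopakumar--Vafa invariant as the degree of its virtual class.

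\begin{proposition}
$\deg[M_\beta]^{vir}=n_\beta$.
\end{proposition}

\begin{proof}
A stable sheaf is simple, so it is supported scheme-theoretically on a fiber of $f$. The image of a nonzero section is $\cO_C$ for some curve $C$, and $H^1(\cO_C)=0$ because $R^1f_*\cO_X=0$. By stability the sheaf equals $\cO_C$. Conversely, $\cO_C$ is stable if $\chi(\cO_C)=1$.

The curve $C$ is a Weil divisor on one of the normal surfaces $\tilde S_i$ or $S_J$. So $M_\beta$ is finite over $\Sigma$. On $\tilde S_i$ the condition $\chi(\cO_C)=1$ says that $C$ is a positive root, and then $\cO_C$ is rigid on the surface. Over $\Sigma_i^\circ$, therefore, $M_\beta$ is an \'etale cover whose sheets are the roots of class $\beta$. Call this part $M^\circ$. Its obstruction bundle is $\Omega^1_{M^\circ}$.

Let $p\in P$. Choose $y\in\fh$, fixed by $\fW_J$, with $\alpha(y)\neq0$ for all $\alpha\notin R_J$. Deform $X$ near $f^{-1}(p)$ by replacing $x(t)$ with $x(t)+\epsilon y$. The relative obstruction theory \cite{HT} involves only a neighborhood of the support of a sheaf. Near a point over $p$, it presents the relative moduli space as the zero locus of a map $\sigma_0+\epsilon\sigma_1+\cdots$ from a manifold $U$ to $\C^{\dim U}$.

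The image of $\sigma_1$ in the obstruction sheaf is the obstruction to deforming the sheaf to first order in $\epsilon$. On $M^\circ$ the semiregularity map \cite{BF} identifies it, up to sign, with $\bigl(\partial_\epsilon\int_\alpha\varpi/dt\bigr)dt$. By (R3) this is a unit times $dt$. Extend these local sections to a $C^\infty$ section of the obstruction sheaf on $M_\beta$. Counted with signs, it has $\sum_i\kappa_i\,\#\{\alpha\in R_i:[\alpha]=\beta\}$ zeros on $M^\circ$.

The virtual degree is the intersection number of the normal cone with a lift of this section. The points over $p$ contribute the number of zeros of $\sigma_0+\epsilon\sigma_1+\cdots$, that is, the length of the moduli space on the deformed threefold. This moduli space is a finite complete intersection, so its length is unchanged by a further small perturbation of the classifying map.

After a general perturbation all exceptional curves have normal bundle $\cO(-1)^2$. There is one of class $\beta$ for each zero in $t$ of
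\[
\prod_{\alpha\in R_p,\ [\alpha]=\beta}\alpha\bigl(x(t)+\epsilon y\bigr),
\]
counted with multiplicity. The factors with $\alpha\in R_p^0$ are nonzero constants, and the others have $\sum v(\alpha)$ zeros near $t=0$. The total is $n_\beta$.
\end{proof}

\end{document}
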